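\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\paragraph#1{\medskip\noindent\textbf{#1}}
\def\reals{{\mathbb R}}
\def\ph{{\varphi}}
\def\sm{{\,\setminus\,}}

\title{Minimizing Maximum Cost on a Single Machine in Almost Linear Time\\
via Budgeted Recursion and Parametric Simulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{maximum cost} scheduling problem, $n$ jobs are to be run on one
machine subject to $m$ precedence constraints. Each job pays an arbitrary
nondecreasing function of its completion time, and the largest payment is to be
minimized. Lawler solved the problem in $O(n^2)$ time in 1973. In 1983, Baker,
Lawler, Lenstra and Rinnooy Kan obtained the same bound when jobs have release
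dates and may be preempted. As far as we know, no subquadratic strongly
polynomial algorithm has been given for general cost functions, even without
precedence constraints and release dates.

We solve both problems deterministically in
$(n+m)\cdot 2^{O(\sqrt{\log n\log\log n})}$ time and linear space. The model is
that of the classical algorithms: the data are real numbers, and the cost
functions can only be evaluated. We also show that $n^{1+o(1)}$ evaluations
suffice for every precedence graph, whereas $\binom n2$ are needed to produce
the particular schedule prescribed by Lawler's rule. The main tool is a
reduction of the decision problem to much smaller problems of the same kind,
each with a bound on the number of jobs that it has to place. The reduction can
be carried out at the unknown optimum with few calls to the decision procedure.
\end{abstract}

\section{Introduction}

Consider a workshop with a single machine and $n$ orders to fill. Every customer
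grows more unhappy with time, each in a different way, and the workshop wants to
keep its unhappiest customer as content as possible. Formally, job $j$ has a
processing time $p_j>0$, a release date $r_j\ge0$, and a nondecreasing cost
function $f_j:[0,\infty)\to\reals$. We are also given an acyclic graph with $m$
arcs on the jobs, where an arc $j\to k$ forbids starting $k$ before $j$ is
complete. No job may start before its release date. The machine handles one job
at a time, and may interrupt a job and resume it later. The goal is to minimize
\[
 f_{\max}=\max_j f_j(C_j),
\]
where $C_j$ is the completion time of $j$. The standard name of this problem is
$1|\mathit{pmtn},\mathit{prec},r_j|f_{\max}$. When all release dates are zero,
interruptions do not help, and it becomes $1|\mathit{prec}|f_{\max}$. The
objective includes maximum lateness, maximum weighted tardiness and maximum
stretch.

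Lawler~\cite{Law73} solved $1|\mathit{prec}|f_{\max}$ by the
\emph{least-cost-last rule}. Let $t$ be the total processing time of the
remaining jobs. Among those that have no remaining successor, put last a job
that minimizes $f_j(t)$, and repeat. This takes $O(n^2)$ time. Baker, Lawler,
Lenstra and Rinnooy Kan~\cite{BLLR83} extended the rule to release dates and
preemption within the same bound. These are the algorithms and bounds found in
textbooks; see Lenstra and Shmoys~\cite{LS20}. We are not aware of any $o(n^2)$
bound for general cost functions that is independent of the numerical data, even
for $m=0$ and no release dates.

\paragraph{Our results.}
We give a deterministic, strongly polynomial algorithm for
$1|\mathit{pmtn},\mathit{prec},r_j|f_{\max}$, and thus for
$1|\mathit{prec}|f_{\max}$, that runs in
\[
 (n+m)\cdot 2^{O(\sqrt{\log n\log\log n})}=(n+m)^{1+o(1)}
\]
time and uses $O(n+m)$ space (Theorem~\ref{thm:main}). This is within a factor
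$n^{o(1)}$ of the input size. It improves on the classical bounds by a
polynomial factor whenever $m\le n^{2-\varepsilon}$ for a fixed
$\varepsilon>0$. A variant makes only $n^{1+o(1)}$ evaluations of the cost
functions, however dense the graph is (Theorem~\ref{thm:eval}).

Such bounds cannot come from a faster implementation of the least-cost-last
rule, since its output takes $\binom n2$ evaluations to determine. We start
instead from the decision problem of whether $f_{\max}\le\lambda$ is attainable.
The bound $\lambda$ gives each job a deadline, but an evaluation only tells us
on which side of a chosen time this deadline lies. The possible completion times
are exponentially many and may be arbitrarily close together. Hence we can
neither sort the deadlines nor list the candidates for the optimum.

We attach to the decision problem a \emph{budget} $w$, and ask, roughly, whether
$w$ jobs can be placed at the end of the schedule. We search the time axis for
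the point at which $w$ jobs have become affordable. To speed up this search we
solve a small auxiliary problem, in which a few jobs are kept, the shorter ones
are assumed to be placed already, and the longer ones are assumed never to be
placed. These assumptions may be false, but we show that every outcome yields
progress proportional to the size of the auxiliary problem. This reduces a
problem of size $W$ to $O(b\log b)$ problems of size $O(W/b)$, for a parameter
$b$. We then run the same reduction just below the unknown optimum. Each small
problem has one threshold value of $\lambda$ for each budget, and to solve it at
the unknown value it is enough to locate the optimum among these thresholds.

\paragraph{Background.}
Faster algorithms are known when the cost functions have a special form. Maximum
lateness is minimized by the earliest-due-date rule, which extends to release
dates with preemption~\cite{Hor74} and, after adjusting the dates, to precedence
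constraints (see~\cite{LS20}). We use this adjustment and this rule in the first
and last steps of our algorithm. For maximum weighted tardiness, Hochbaum and
Shamir~\cite{HS89} gave an $O(n\log^2n)$ algorithm, and Fields and
Frederickson~\cite{FF90} obtained $O(m+n\log n)$. For integer data one can also
bisect on $\lambda$ and on each deadline, at a cost that depends on the
magnitudes of the numbers.

Running a decision procedure at the unknown optimum is Megiddo's parametric
search~\cite{Meg79,Meg83}. It has quadratic overhead unless comparisons can be
grouped, which is usually achieved with a parallel algorithm. Ben Avraham,
Filtser, Kaplan, Katz and Sharir~\cite{BFKKS15} group the comparisons of a
sequential procedure by exploring ahead in phases, and settling each phase with
one binary search. Our simulation also proceeds in such phases, with a recursive
optimization in place of their exploration of a bifurcation tree. Recursive
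calls with a small budget, whose answers are tested against the full problem,
appear in the heap selection algorithm of Karp, Saks and Wigderson~\cite{KSW86};
see also Borst et al.~\cite{BDHK22}. Schieber~\cite{Sch98} used recursive
parametric search, with an overhead of the same form as ours, for $k$-link paths
in Monge graphs. Giving special treatment to quantities that exceed the
remaining uncertainty is familiar from strongly polynomial flow
algorithms~\cite{Tar85,Orl93}. The only result that we use without proof is a
standard data structure for dynamic forests.

\section{Preliminaries}\label{sec:prelim}

Addition, subtraction, halving and comparison of reals take constant time, as
does one evaluation of a cost function. Costs are only compared with each other.
A \emph{time} is a nonnegative real, logarithms are binary, and we assume
$n\ge16$.

\paragraph{Preparing the input.}
In topological order, replace $r_k$ by $\max\{r_k,r_j\}$ for each arc $j\to k$.
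This does not change the feasible schedules. Number the jobs $1,\dots,n$ so that
$r_1\le\dots\le r_n$ and every arc goes to a larger number. For a set $S$ of
jobs, write $p(S)=\sum_{j\in S}p_j$ and $S_{\ge i}=\{j\in S: j\ge i\}$.

Next, route the arcs leaving each job through a binary out-tree of dummy nodes,
and those entering it through a binary in-tree. We get an acyclic graph $G$ with
$N=O(n+m)$ nodes, in which all indegrees and outdegrees are at most two.
Reachability between jobs is unchanged, and every dummy node is reachable from a
job. Dummy nodes get the constant cost function $\min_j f_j(0)$. A set of nodes
is \emph{closed} if it contains all successors of its members.

Fix an order on the successors of each node. Define the list $L_k$ of a node $k$
as the concatenation of the lists of its successors, followed by $k$. These
lists may have repetitions and are never constructed. The nodes of $L_k$ are
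those reachable from $k$, including $k$, and the nodes of any prefix of $L_k$
form a closed set.

\paragraph{Clocks.}
A \emph{clock} on a set $H$ of jobs is a function of the form
\[
 \ph(S)=\max\bigl(\{\zeta\}\cup\{z_i+p(S_{\ge i}) : i\in S\}\bigr),
 \qquad S\subseteq H,
\]
where $\zeta$ and the $z_i$ are times and $z_i$ is nondecreasing in $i$. A clock
is monotone under inclusion. We keep sets of jobs sorted by number, so a clock
can be evaluated in linear time. For $\zeta=0$ and $z_i=r_i$, the value $\ph(S)$
is the time needed to finish $S$ alone.

\begin{lemma}\label{lem:clock}
If $H'$ and $K$ are disjoint subsets of $H$, then $X\mapsto\ph(X\cup K)$ is a
clock on $H'$. Its parameters can be computed in linear time.
\end{lemma}
\begin{proof}
Put $\zeta'=\ph(K)$ and
$z'_j=\max\{z_i+p(K_{\ge i}) : i\in K\cup\{j\},\ i\le j\}$ for $j\in H'$. These
are computed by suffix sums and prefix maxima. The term of $i\in X\cup K$ in
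$\ph(X\cup K)$ is $z_i+p(K_{\ge i})+p(X_{\ge i})$. It is at most $\zeta'$ if
$X_{\ge i}$ is empty, and otherwise at most $z'_j+p(X_{\ge j})$ for
$j=\min X_{\ge i}$. Also $\zeta\le\zeta'$. Conversely, $\zeta'$ and all
$z'_j+p(X_{\ge j})$ with $j\in X$ are at most $\ph(X\cup K)$.

Finally let $j<j'$ be in $H'$. Every term of $z'_j$ with $i\in K$ is a term of
$z'_{j'}$. The term with $i=j$ is at most the term of the least element of
$K\cup\{j'\}$ that exceeds $j$. Hence $z'_j\le z'_{j'}$.
\end{proof}

\paragraph{Subproblems.}
A \emph{subproblem} $I=(D,H,\ph,w)$ consists of a closed set $D$ of
\emph{deleted} nodes, a set $H$ of jobs disjoint from $D$, a clock $\ph$ on $H$,
and an integer \emph{budget} $1\le w\le N$. Its \emph{size} is $\max\{|H|,w\}$.
The graph $G$ is shared by all subproblems and does not count towards their
size.

A \emph{level} is a downward closed set $\Gamma\subseteq\reals$ of acceptable
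costs. We allow this generality in order to treat $(-\infty,\lambda]$ and
$(-\infty,\lambda)$ together. Fix $I$ and $\Gamma$. A node $k$ is \emph{cheap}
at time $t$ if $f_k(t)\in\Gamma$; it is then cheap at all earlier times. For
each $j\in H$, take the longest prefix of $L_j$ all of whose nodes are in $D$ or
cheap at $t$. Let $R(t)$ be the set of nodes outside $D$ that occur in these
prefixes, and put
\[
 g(t)=\ph(H\sm R(t)).
\]
Informally, $R(t)$ contains the jobs that can afford to finish as late as $t$,
and $g(t)$ is the time needed for the other jobs.

\begin{lemma}\label{lem:R}
(a) The set $D\cup R(t)$ is closed. The set $R(t)$ can only grow, and $g(t)$ can
only decrease, when $t$ decreases or $\Gamma$ grows.

\noindent(b) A job $j\in H$ is in $R(t)$ if and only if every node of $L_j$ is
in $D$ or cheap at $t$.

\noindent(c) Suppose that $Y=\emptyset$, or that $Y=R(c)$ and $t\le c$. Let
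$H'\subseteq H\sm Y$, and define $R'$ from $D\cup Y$ and $H'$ as $R$ is defined
from $D$ and $H$. Then $H'\cap R'(t)=H'\cap R(t)$. Moreover
$R'(t)\subseteq R(t)\sm Y$, with equality if $H'=H\sm Y$.
\end{lemma}
\begin{proof}
Part (a) and the ``if'' direction of (b) are immediate. If $j\in R(t)$, then by
closedness all nodes of $L_j$ lie in $D\cup R(t)$, and the nodes of $R(t)$ are
cheap at $t$. In (c), all nodes of $Y$ are cheap at $t$, so adding them to $D$
changes neither the prefixes nor the condition in (b). The lists of the jobs in
$H\cap Y$ contain no node outside $D\cup Y$, which gives the last equality.
\end{proof}

\paragraph{Descents and thresholds.}
A time $t$ is \emph{heavy} if $|R(t)|\ge w$, and \emph{light} otherwise. Every
heavy time is smaller than every light time. A \emph{barrier} is a light time
$t$ with $g(t)\ge t$. A \emph{descent} is a sequence of times
\begin{equation}\label{eq:descent}
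 t_0=\ph(H),\qquad g(t_i)\le t_{i+1}\le t_i\quad(0\le i<q),
\end{equation}
that has at most $w$ terms and whose last term $t_q$ is heavy or a barrier. By
monotonicity, $g(t_i)\le t_i$ for all $i\le q$. In particular $g(t_q)=t_q$ if
$t_q$ is a barrier.

A descent always exists. The \emph{plain iteration} sets $t_{i+1}=g(t_i)$ until
it reaches a heavy time or a barrier. If it does not stop at $t_i$, then
$g(t_i)<t_i$, so $R(t_i)$ properly contains $R(t_{i-1})$ (for $i=0$, it is
nonempty). Thus $i+1\le|R(t_i)|<w$, and there are at most $w$ terms.

\begin{lemma}\label{lem:threshold}
(a) If $g(t)\ge t$, then all terms of any sequence satisfying
\eqref{eq:descent} are at least $t$. Consequently, a descent ends at a heavy
time if and only if there is no barrier.

\noindent(b) There is a \emph{threshold} $\theta(I)\in\reals\cup\{\infty\}$ such
that, for every level $\Gamma$, there is no barrier if and only if
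$\theta(I)\in\Gamma$.
\end{lemma}
\begin{proof}
(a) We have $t_0\ge g(t)\ge t$, and $t_i\ge t$ implies
$t_{i+1}\ge g(t_i)\ge g(t)\ge t$. If $t$ is light, all terms are therefore
light. If there is no barrier, a descent ends at a heavy time by definition.

(b) Let $V$ be the finite set of all values $f_k(\ph(S))$, for nodes $k$ and
$S\subseteq H$. The plain iteration depends only on $\Gamma\cap V$, and by (a)
so does the existence of a barrier. If $\Gamma\cap V$ is empty, $t_0$ is a
barrier. A barrier remains one when $\Gamma$ shrinks. So we can take for
$\theta(I)$ the least $x\in V$ such that there is no barrier at level
$(-\infty,x]$, or $\infty$ if no such $x$ exists.
\end{proof}

The scheduling instance corresponds to the subproblem $I_0$ with $D=\emptyset$,
$H=\{1,\dots,n\}$, $\zeta=0$, $z_i=r_i$ and $w=N$. Lemma~\ref{lem:schedule} will
show that $\theta(I_0)$ is the optimal cost.

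\paragraph{Probes.}
To \emph{probe} a time $t$ is to decide whether it is heavy and, if it is light,
to compute $R(t)$ and $g(t)$. We need to do so in time that depends on the size
of the subproblem, although a single list $L_j$ may involve most of $G$.

We maintain a forest on the undeleted nodes, in which the parent of a node is
its first undeleted successor. Since the deleted set is closed, the root of the
tree containing $j$ is the first undeleted node of $L_j$. Euler tour
trees~\cite{HK99,Tar97} store a rooted forest on $N$ nodes in $O(N)$ space and
support each of the following in $O(\log N)$ worst-case time: cutting a node
from its parent, attaching a root to a node of another tree, finding the root of
a node's tree, marking or unmarking a node, and testing whether a tree has a
marked node.

We only delete roots, which keeps the deleted set closed. A root has at most two
children. To delete it we cut them off, and attach each to its other successor
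if that successor exists and is undeleted. Thus a deletion takes $O(\log N)$
time, and so does undoing the most recent deletion. Every procedure for a
subproblem is entered and left with exactly the set $D$ of that subproblem
deleted.

\begin{lemma}\label{lem:probe}
Given a subproblem of size at most $W$ and a time $t$, we can compute in
$O(W\log N)$ time, without knowing $\Gamma$, distinct nodes $k_1,\dots,k_\ell$,
where $\ell\le w$, and their costs $x_i=f_{k_i}(t)$, with the following property.
For any level $\Gamma$, let $u\ge0$ be maximal with $x_1,\dots,x_u\in\Gamma$. If
$u=w$ then $t$ is heavy, and otherwise $R(t)=\{k_1,\dots,k_u\}$. A probe
therefore takes $O(W\log N)$ time and $O(\log N)$ tests of membership in
$\Gamma$.
\end{lemma}
\begin{proof}
Mark the jobs of $H$, and keep the roots $k$ of the trees that have a marked
node in a heap, with keys $f_k(t)$. Repeatedly extract a root of least key and
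delete it, until the heap is empty or $w$ nodes have been deleted. After a
deletion, only the trees that now contain the former children can contribute new
roots to the heap. Record the deleted nodes in order, then restore them and
remove the marks.

When $k_i$ is deleted, it is the first undeleted node of some $L_j$ with
$j\in H$. For $i\le u$ it is cheap and the earlier nodes of that list are in $D$
or cheap, so $k_i\in R(t)$. If $u<w$, then after $u$ deletions no root in the
heap is cheap. For each $j\in H$, the list $L_j$ is then either entirely deleted
or its first undeleted node is not cheap. Hence $R(t)$ has no further nodes. We
find $u$ by binary search on the prefix maxima of $x_1,\dots,x_\ell$.
\end{proof}

The lemma also supplies an order in which the nodes of $R(t)$ can be deleted.

\section{Decision procedure for a budgeted subproblem}\label{sec:decision}

In this section we compute a descent for a given subproblem and level. By
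Lemma~\ref{lem:threshold}, a descent at level $(-\infty,\lambda]$ decides
whether $\theta(I)\le\lambda$.

Call a light time $c$ a \emph{cut} if $c$ is a barrier or $g(c)$ is heavy. Once
a cut is known, we can discard all jobs outside $R(c)$
(Lemma~\ref{lem:kernel}), so that fewer than $w$ jobs remain. We combine two
algorithms, both of which take an integer parameter $s\ge1$. They may
\emph{delegate} a subproblem of size at most $2s$, that is, request a descent
for it at the same level. Any descent is an acceptable answer.

\paragraph{Algorithm 3.1} finds a cut, delegating at most $1+(2|H|+w)/s$
subproblems.

\paragraph{Algorithm 3.2} finds a descent, by alternately discarding jobs and
halving the budget.

\medskip
We describe the algorithms first, and analyze them in
Section~\ref{sec:decanalysis}.

\subsection{Algorithm 3.1: Finding a cut}

We assume that $\ph(H)$ is light. We first probe $\zeta$. Since
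$g(\zeta)\ge\zeta$, it is a barrier if it is light, and then we return it.
Otherwise we maintain a heavy time $a$ and a light time $c$, initially
$a=\zeta$ and $c=\ph(H)$. Each subsequent probe of a time $t$ sets
$a\leftarrow\max\{a,t\}$ if $t$ is heavy, and $c\leftarrow\min\{c,t\}$ if $t$ is
light.

\emph{As soon as $g(c)\ge c$ or $g(c)\le a$, we stop and return $c$}, which is
then a cut. While the algorithm runs we thus have $a<g(c)<c$. We write
\[
 S=H\sm R(c),\qquad \gamma=g(c)-a,
\]
and call $\gamma$ the \emph{gap}. Neither $S$ nor $\gamma$ ever grows. A
\emph{bisection} is a probe of $t=a+\gamma/2$. If the algorithm does not stop,
the gap is at least halved: either $a$ becomes $t$, or $c$ becomes $t$ and then
$g(c)<t$.

We begin with a binary search, by probes, through the times $z_i$. Afterwards
none of them lies in $(a,c)$. Since $z_i\le g(c)<c$ for $i\in S$, from now on
\begin{equation}\label{eq:heads}
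 \zeta\le a,\qquad z_i\le a\quad\text{for all } i\in S.
\end{equation}

Call $j\in S$ \emph{relevant} if $z_i+p(S_{\ge i})>a$ for some $i\in S$ with
$i\le j$. A relevant job is \emph{short} if $p_j<\gamma$, and \emph{long}
otherwise. We now perform rounds, each with three stages, until the algorithm
stops.

\paragraph{Stage I.}
Let $B$ consist of the $s$ short jobs with the largest processing times, and let
$Z$ consist of the other short jobs. Let $A$ consist of the $s$ long jobs with
the smallest numbers, and let $K$ consist of the other long jobs. If there are
fewer than $s$ jobs of either kind, $B$ or $A$ takes all of them. Delegate
\[
 I'=\bigl(D\cup R(c),\ A\cup B,\ X\mapsto\ph(X\cup K),\ s\bigr),
\]
and let $t_0,\dots,t_q$ be the descent received. The clock of $I'$ always counts
the jobs of $K$ and never counts those of $Z$.

\paragraph{Stage II.}
Search through $t_0,\dots,t_q$ by binary search, using probes for $I$. This
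probes the last term that is light for $I$ and the first term that is heavy for
$I$, whichever of them exist.

\paragraph{Stage III.}
Perform $\lceil\log N\rceil$ bisections.

\subsection{Algorithm 3.2: Halving the budget}

Given $I=(D,H,\ph,w)$, we proceed as follows.

\begin{enumerate}
\item If the size of $I$ is at most $2s$, delegate $I$ and return the answer.
\item Probe $\ph(H)$. If it is heavy, return the one-term sequence $\ph(H)$.
\item Find a cut $c$ by Algorithm 3.1, and replace $I$ by
\[
 I_c=\bigl(D,\ H\cap R(c),\ X\mapsto\ph(X\cup(H\sm R(c))),\ w\bigr).
\]
In the remaining steps $H$, $\ph$ and $R$ refer to this new subproblem.
\item Call Algorithm 3.2 on $(D,H,\ph,\lceil w/2\rceil)$. Let $\sigma$ be the
result and $y$ its last term. Probe $y$ with budget $w$. If $y$ is heavy or a
barrier, return $\sigma$.
\item Call Algorithm 3.2 on $(D\cup R(y),\,H\sm R(y),\,\ph,\,w-|R(y)|)$, with
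$\ph$ restricted to the remaining jobs. Return $\sigma$ followed by the result.
\end{enumerate}

\subsection{The overall decision procedure}\label{sec:overalldec}

Put
\[
 E=2^{\sqrt{\log N\log\log N}},
\]
and let $b$ be the least power of two that is at least $E$; note that $b\ge8$.
The procedure receives a subproblem and a power of two $W\le2N$ that bounds its
size. If $W\le b$, it runs the plain iteration. Otherwise it runs Algorithm 3.2
with $s=W/b$. We refer to this computation, without the work of answering the
delegated subproblems, as \emph{the reduction}. The decision procedure runs the
reduction and answers each delegated subproblem recursively, with the size bound
$2W/b$.

\begin{theorem}\label{thm:decision}
Given a subproblem of size at most $W$ and a level in which membership can be
tested in constant time, a descent can be computed in $W\cdot E^{O(1)}$ time,
with $O(W)$ space in addition to the forest.
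\end{theorem}

\subsection{Analysis and correctness}\label{sec:decanalysis}

\begin{lemma}\label{lem:rounds}
Algorithm 3.1 returns a cut after starting at most $1+(2|H|+w)/s$ rounds.
\end{lemma}
\begin{proof}
As the algorithm runs, $S$ shrinks, $a$ increases and $\gamma$ decreases, all in
the weak sense. So the sets of relevant jobs and of short jobs can only shrink.
None of the three summands of
\[
 \Phi=\#\{\text{short jobs}\}+\bigl(w-|R(c)|\bigr)+\#\{\text{relevant jobs}\}
\]
ever increases, and $0<\Phi\le2|H|+w$. We show that a round in which the
algorithm does not stop decreases one of the summands by at least $s$.

Let $a_0,c_0,S_0$ be the values of $a,c,S$ when the round begins, and let $R'$
and $g'$ refer to $I'$. Every term of the descent received satisfies
$t_i\le\ph(A\cup B\cup K)\le g(c_0)<c_0$. For $t\le c_0$, Lemma~\ref{lem:R}(c)
gives
\[
 g'(t)=\ph(Y_t),\qquad\text{where } Y_t=\bigl((A\cup B)\sm R(t)\bigr)\cup K .
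\]
We claim that
\begin{equation}\label{eq:approx}
 g(t)\le\max\{a_0,g'(t)\}+p(Z)\qquad\text{for } t\le c_0 .
\end{equation}
Put $T=H\sm R(t)\subseteq S_0$. As $\zeta\le a_0$, it suffices to bound
$z_i+p(T_{\ge i})$ for $i\in T$. If $i$ was not relevant when the round began,
this is at most $a_0$. Otherwise all jobs of $T_{\ge i}$ were relevant, so they
belong to $Y_t\cup Z$, and
\[
 z_i+p(T_{\ge i})\le z_i+p\bigl((Y_t)_{\ge i}\bigr)+p(Z).
\]
If $(Y_t)_{\ge i}$ is empty, the right side is at most $a_0+p(Z)$ by
\eqref{eq:heads}. If it has a least element $i'$, then $z_i\le z_{i'}$, and the
right side is at most $\ph(Y_t)+p(Z)$. This proves \eqref{eq:approx}. There are
now three cases.

(i) \emph{Some term of the descent is heavy for $I$.} Let $t_i$ be the first
one, and put $t_{-1}=c_0$. Then $g'(t_{i-1})\le t_i$; for $i=0$ this holds
because $t_0$ is the largest value of the clock of $I'$. After Stage II we have
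$c\le t_{i-1}$ and $a\ge\max\{a_0,t_i\}$. By \eqref{eq:approx},
\[
 g(c)\le g(t_{i-1})\le a+p(Z),
\]
that is, $\gamma\le p(Z)$. As $\gamma>0$, the set $Z$ is nonempty, so $|B|=s$.
The choice of $B$ gives $p(Z)\le N\min_{j\in B}p_j$. After Stage III, therefore,
$\gamma\le\min_{j\in B}p_j$, and the $s$ jobs of $B$ are no longer short.

(ii) \emph{All terms are light for $I$, and $t_q$ is heavy for $I'$.} After
Stage II we have $c=t_q$. By Lemma~\ref{lem:R}(c),
$R'(t_q)\subseteq R(t_q)\sm R(c_0)$. Hence $|R(c)|$ has grown by at least $s$.

(iii) \emph{All terms are light for $I$, and $t_q$ is a barrier for $I'$.} Again
$c=t_q$ after Stage II. If $K$ were disjoint from $R(t_q)$, we would have
$Y_{t_q}\subseteq H\sm R(t_q)$. This would give $g(t_q)\ge g'(t_q)\ge t_q$, and
the algorithm would have stopped. So some $k\in K$ has left $S$. In particular
$K$ is nonempty, and $|A|=s$. Since $k$ was long, every $i\in S$ with $i<k$ now
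satisfies
\[
 z_i+p(S_{\ge i})\le z_i+p\bigl((S_0)_{\ge i}\bigr)-p_k
 \le g(c_0)-p_k\le a_0\le a .
\]
Thus no job with a number smaller than $k$ is relevant any more. This includes
the $s$ jobs of $A$.
\end{proof}

\begin{lemma}\label{lem:kernel}
If $c$ is a cut for $I$, then $I_c$ has fewer than $w$ jobs, and every descent
for $I_c$ is a descent for $I$.
\end{lemma}
\begin{proof}
The first claim holds because $c$ is light. Let $R'$ and $g'$ refer to $I_c$. By
Lemma~\ref{lem:R}(c),
\[
 g'(t)=\ph\bigl(H\sm(R(t)\cap R(c))\bigr)=g(\max\{t,c\})\ge g(t).
\]
A descent for $I_c$ starts at $\ph(H)$, and so it satisfies \eqref{eq:descent}
for $I$. The lists of the jobs of $I_c$ lie in the closed set $D\cup R(c)$.
Hence $R'(t)\subseteq R(c)$ for all $t$, and no time is heavy for $I_c$. The
last term $t_q$ therefore satisfies $g'(t_q)=t_q$. If $t_q\ge c$, then $t_q$ is
light for $I$ and $g(t_q)=t_q$, so it is a barrier for $I$. If $t_q<c$, then
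$t_q=g(c)<c$. In this case $c$ is not a barrier, and $t_q$ is heavy for $I$ by
the definition of a cut.
\end{proof}

\begin{lemma}\label{lem:reduction}
Given correct answers to the subproblems that it delegates, the reduction
computes a descent. It delegates $O(b\log b)$ subproblems of size at most
$2W/b$, and none if $W\le b$. It makes $O(b\log^3N)$ tests of membership in
$\Gamma$, and uses $O(bW\log^3N)$ further time and $O(W)$ space. Whenever it
tests or delegates, fewer than $W$ nodes are deleted in addition to the initial
set $D$.
\end{lemma}
\begin{proof}
For $W\le b$ the plain iteration makes at most $b$ probes, and the claims follow
from Lemma~\ref{lem:probe}. Let $W>b$.

By induction and Lemma~\ref{lem:kernel}, a call of Algorithm 3.2 at depth $d$
has budget at most $W/2^d$ and at most $2W/2^d$ jobs. At depth $\log b$ its size
is at most $2s$, so the recursion ends there at the latest.

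We prove correctness from the leaves upwards. Steps 1 and 2 return descents,
Step 3 is justified by Lemma~\ref{lem:kernel}, and Step 4 returns only a
descent. Suppose that Step 5 is reached. Then $|R(y)|<w$ and $g(y)<y$. So $y$
was heavy for the budget $\lceil w/2\rceil$, and the budget in Step 5 lies
between $1$ and $\lfloor w/2\rfloor$. The second descent starts at
$\ph(H\sm R(y))=g(y)<y$. By Lemma~\ref{lem:R}(c), at times $t\le y$ the
subproblem of Step 5 has the same function $g$ and the same heavy times as the
current subproblem. The concatenation thus satisfies \eqref{eq:descent}, ends at
a heavy time or a barrier, and has at most $w$ terms.

At most $b$ calls end in Step 1, and fewer than $b$ calls pass it. By
Lemma~\ref{lem:rounds}, the total number of rounds is at most
\[
 \sum_{0\le d<\log b}2^d\Bigl(1+\frac{5W}{2^ds}\Bigr)\le b+5b\log b .
\]
A round delegates one subproblem and makes $O(\log N)$ probes. Each call makes
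$O(\log N)$ probes outside its rounds. This gives $O(b\log^2N)$ probes, all on
subproblems of size at most $W$. Selecting $A$ and $B$, forming a clock, and
deleting or restoring $R(c)$ or $R(y)$ each take $O(W\log N)$ time. The bounds
on time and tests now follow from Lemma~\ref{lem:probe}.

A call at depth $d$ stores $O(W/2^d)$ words, which gives the space bound.
Finally, the number of additionally deleted nodes plus the current budget does
not increase from a call to its children, so it is at most $W$. Stage I deletes
fewer nodes than the current budget, and a probe restores its deletions before
making any test.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decision}]
Correctness follows by induction from Lemma~\ref{lem:reduction}. The running
time satisfies
\[
 T_{\rm dec}(W)\le O(b\log b)\,T_{\rm dec}(2W/b)+O(bW\log^3N),
\]
without the first term when $W\le b$. The depth of this recursion is
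$h=O(\log N/\log b)=O(\sqrt{\log N/\log\log N})$. The sum of the size bounds
grows by a factor $O(\log N)$ from one depth to the next. Hence
$T_{\rm dec}(W)\le (O(\log N))^{h}\cdot O(bW\log^3N)=W\cdot E^{O(1)}$. The space
bounds of the nested calls form a geometric series.
\end{proof}

\section{Optimization via recursive simulation}\label{sec:opt}

We turn to computing the threshold $\theta(I)$. Lemma~\ref{lem:reduction} shows
that the reduction itself asks very few questions about the level. What remains
is to answer the delegated subproblems when the level is unknown.

\subsection{Algorithm 4.1: Computing the threshold}

Given $I$ and a size bound $W$ as in Section~\ref{sec:overalldec}, we run the
reduction on $I$ at the level
\[
 \Gamma^*=\{x\in\reals : x<\theta(I)\}.
\]

\paragraph{Membership tests.}
To test whether $x\in\Gamma^*$, we restore the additionally deleted nodes, run
the decision procedure on $I$ at level $(-\infty,x]$, and delete those nodes
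again. By Lemma~\ref{lem:threshold}, $x\in\Gamma^*$ exactly when the resulting
descent ends at a barrier.

\paragraph{Delegated subproblems.}
Let $J$ be a delegated subproblem, with budget $v$. For $1\le u\le v$, let
$\theta_u$ be the threshold of $J$ with its budget changed to $u$. A barrier for
the budget $u$ is also a barrier for $u+1$, so $\theta_1\le\dots\le\theta_v$. By
binary search we find the largest $u$ with $\theta_u\in\Gamma^*$. Each step
computes one threshold by a recursive call of Algorithm 4.1, with the size bound
$2W/b$, and then makes one membership test (unless this threshold is $\infty$,
which is not in $\Gamma^*$). We put $\Gamma_0=(-\infty,\theta_u]$. If no such
$u$ exists, we put $u=0$ and $\Gamma_0=\emptyset$. We answer with a descent for
$J$ at level $\Gamma_0$, computed by the decision procedure.

A recursive call does not refer to $\Gamma^*$. It works just below its own
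threshold, and runs its membership tests on its own, smaller, subproblem.

\paragraph{The output.}
Let $t$ be the last term of the descent produced by the reduction. We compute
the costs $x_1,\dots,x_\ell$ of Lemma~\ref{lem:probe} for $I$ and $t$, and find
the first one that is not in $\Gamma^*$, with $O(\log N)$ membership tests. We
return this cost, or $\infty$ if there is none.

\subsection{The overall scheduling algorithm}

We prepare the input as in Section~\ref{sec:prelim}, and compute
$\theta=\theta(I_0)$ by Algorithm 4.1. We then compute a descent
$t_0,\dots,t_q$ for $I_0$ at level $(-\infty,\theta]$. For each job $k$ we find,
by binary search, the least index $i$ with $f_k(t_i)\le\theta$. Let $e(j)$ be
the maximum of these indices over the jobs reachable from $j$, including $j$.
All values $e(j)$ are obtained in one pass in reverse topological order.

Jobs with larger $e(j)$ get higher priority, and ties are broken in favor of the
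smaller number. At every moment the machine runs the released unfinished job of
highest priority. This schedule is constructed in $O(n\log n)$ time with a heap.
It interrupts a job only when another is released.

\begin{theorem}\label{thm:main}
Given $n$ jobs with real processing times and release dates, $m$ precedence
constraints, and evaluation oracles for arbitrary nondecreasing cost functions,
an optimal schedule for $1|\mathit{pmtn},\mathit{prec},r_j|f_{\max}$ can be
computed deterministically in
\[
 (n+m)\cdot2^{O(\sqrt{\log n\log\log n})}
\]
time and $O(n+m)$ space. The schedule has at most $n-1$ preemptions, and none if
all release dates are zero. In particular, the same bounds hold for
$1|\mathit{prec}|f_{\max}$.
\end{theorem}

\paragraph{Remark.}
All times are obtained from the $p_j$ and $r_j$ by polynomially many additions,
subtractions and halvings. For rational input their encoding lengths are
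therefore polynomial, and the algorithm is strongly polynomial in the usual
oracle sense.

\subsection{Analysis and correctness}

\begin{lemma}\label{lem:optcorrect}
Algorithm 4.1 returns $\theta(I)$.
\end{lemma}
\begin{proof}
By induction on $W$, the recursive calls return correct thresholds. We first
show that the answer given for a delegated subproblem $J$ is a descent at level
$\Gamma^*$. Let $R_0,g_0$ and $R^*,g^*$ refer to $J$ at the levels
$\Gamma_0\subseteq\Gamma^*$. We have $R_0(t)\subseteq R^*(t)$ and
$g^*(t)\le g_0(t)$ for all $t$, so the answer satisfies \eqref{eq:descent} at
level $\Gamma^*$. Let $y$ be its last term. If $y$ is heavy at level $\Gamma_0$,
it is heavy at level $\Gamma^*$, and we are done.

Otherwise $|R_0(y)|<v$ and $g_0(y)\ge y$. We have $|R_0(y)|\ge u$. This is
trivial for $u=0$, and for $u\ge1$ it holds because $\theta_u\in\Gamma_0$, so
that there is no barrier for the budget $u$. It follows that $u<v$, and by the
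choice of $u$ we get $\theta_{u+1}\notin\Gamma^*$. Hence there is a time $y'$
with $|R^*(y')|\le u$ and $g^*(y')\ge y'$. By Lemma~\ref{lem:threshold}(a),
$y\ge y'$, and so
\[
 u\le|R_0(y)|\le|R^*(y)|\le|R^*(y')|\le u .
\]
Thus $R^*(y)=R_0(y)$, and $y$ is a barrier for $J$ at level $\Gamma^*$ too.

By Lemma~\ref{lem:reduction}, the reduction produces a descent for $I$ at level
$\Gamma^*$. Since $\theta(I)\notin\Gamma^*$, its last term $t$ is a barrier. The
returned value $\mu$ is not in $\Gamma^*$, so $\mu\ge\theta(I)$. Suppose that
$\mu>\theta(I)$. By Lemma~\ref{lem:probe}, the set $R(t)$ is then the same at
the levels $\Gamma^*$ and $(-\infty,\theta(I)]$. So $t$ is a barrier at the
latter level, contradicting Lemma~\ref{lem:threshold}(b).
\end{proof}

\begin{lemma}\label{lem:opttime}
Algorithm 4.1 takes $W\cdot E^{O(1)}$ time, and $O(W)$ space in addition to the
forest.
\end{lemma}
\begin{proof}
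Each of the $O(b\log b)$ delegated subproblems causes $O(\log N)$ recursive
calls, $O(\log N)$ membership tests, and one further run of the decision
procedure. Together with the tests of the reduction and of the output step,
there are $O(b\log^3N)$ runs of the decision procedure. Each costs
$W\cdot E^{O(1)}$, including the restoration and deletion of fewer than $W$
nodes. Therefore
\[
 T_{\rm opt}(W)\le O(b\log^2N)\,T_{\rm opt}(2W/b)+W\cdot E^{O(1)},
\]
without the first term when $W\le b$. With $h=O(\sqrt{\log N/\log\log N})$ as
before, we get
$T_{\rm opt}(W)\le(O(\log^2N))^{h}\cdot W\cdot E^{O(1)}=W\cdot E^{O(1)}$. The
space is again a geometric series.
\end{proof}

\begin{lemma}\label{lem:schedule}
The optimal cost equals $\theta=\theta(I_0)$, and the schedule constructed above
is feasible and attains it.
\end{lemma}
\begin{proof}
We make two observations about $I_0$, valid at every level. Dummy nodes are
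cheap whenever some job is, so by Lemma~\ref{lem:R}(b) a job $j$ is in $R(t)$
exactly when all jobs reachable from $j$ are cheap at $t$. Also, $R(t)$ is
closed and every node is reachable from a job, so $t$ is heavy exactly when
$R(t)$ contains all jobs.

Let $\lambda<\theta$, and let $t$ be a barrier at level $(-\infty,\lambda]$. The
set $S=H\sm R(t)$ is nonempty and $\ph(S)\ge t$. Choose $i\in S$ with
$r_i+p(S_{\ge i})=\ph(S)$. In any feasible schedule, no job of $S_{\ge i}$
starts before $r_i$, so some $j\in S$ has $C_j\ge t$. As $j\notin R(t)$, some
job $k$ reachable from $j$ has $f_k(t)>\lambda$. Since $C_k\ge C_j\ge t$, the
schedule costs more than $\lambda$. Hence the optimum is at least $\theta$, and
in particular $\theta$ is finite.

Now take the level $(-\infty,\theta]$. The last term $t_q$ of the descent is
heavy, so all $e(j)$ are defined, and $j\in R(t_i)$ if and only if $i\ge e(j)$.
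For an arc $j\to k$ we have $r_j\le r_k$, $e(j)\ge e(k)$ and $j<k$. So $j$ is
released no later than $k$ and has higher priority, and the schedule respects
the arc.

Fix $i$ and let $S=\{j:e(j)\ge i\}$, assuming that it is nonempty. If $i=0$ then
$\ph(S)=t_0$, and otherwise $\ph(S)=g(t_{i-1})\le t_i$. The jobs of $S$ have
priority over all others, so the machine works on $S$ whenever a job of $S$ is
released and unfinished. Consider the last maximal interval during which it
works on $S$. This interval begins at the release date of some job of $S$, and
consists exactly of the jobs of $S$ released from then on. It therefore ends by
time $\ph(S)\le t_i$. Taking $i=e(j)$, we conclude that $C_j\le t_{e(j)}$, and
$f_j(C_j)\le f_j(t_{e(j)})\le\theta$ for every job $j$.
\end{proof}

The preparation, including building the forest, takes $O(N\log N)$ time. Since
$N=O(n+m)$ and $\log N=O(\log n)$, Theorem~\ref{thm:decision} and
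Lemmas~\ref{lem:optcorrect}--\ref{lem:schedule} prove Theorem~\ref{thm:main}.

\section{The number of cost evaluations}\label{sec:eval}

When the cost functions are expensive to evaluate, the number of evaluations is
the natural measure. For this measure the dependence on $m$ disappears.

\begin{theorem}\label{thm:eval}
(a) For every precedence graph, $1|\mathit{pmtn},\mathit{prec},r_j|f_{\max}$ can
be solved deterministically in polynomial time with
$n\cdot2^{O(\sqrt{\log n\log\log n})}$ evaluations.

\noindent(b) Even for unit jobs without release dates or precedence constraints,
a deterministic algorithm needs $\log n!$ evaluations in the worst case to find
an optimal schedule, and $\binom n2$ evaluations to find a schedule that obeys
the least-cost-last rule.
\end{theorem}
\begin{proof}
(a) Run the algorithm on the original graph, without dummy nodes, so that $N=n$.
The degree bound was used only for the time of a deletion in the forest and the
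ensuing update of the heap, which remains polynomial. In the proof of
Lemma~\ref{lem:probe}, a node is evaluated when it enters the heap, and it
leaves the heap only when it is deleted. The heap never holds more than $|H|$
nodes. A probe therefore makes at most $|H|+w$ evaluations, whatever the degrees
are. The recurrences for $T_{\rm dec}$ and $T_{\rm opt}$ then bound the number
of evaluations, and the final step adds $O(n\log n)$.

(b) For a permutation $\pi$, let $f_j(t)$ be $0$ for $t\le\pi(j)$ and $1$
otherwise. The only schedule of cost $0$ puts each job $j$ in position $\pi(j)$.
An evaluation has two possible outcomes, which gives the first bound.

For the second, let $f_j(t)=\lceil t\rceil+\xi_{j,\lceil t\rceil}$, with all
$\xi_{j,i}\in\{0,1/2\}$. These functions are nondecreasing. Run the algorithm
with all $\xi_{j,i}=1/2$. Suppose that it places a job $j$ before position
$i\le n$, and never evaluates $f_j$ in $(i-1,i]$. Changing $\xi_{j,i}$ to $0$
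leaves the output unchanged, and makes $j$ strictly cheaper at time $i$ than the
job in position $i$. The output then violates the rule. So each of the
$\binom n2$ such pairs $(j,i)$ requires its own evaluation.
\end{proof}

\section{Discussion}

Theorems~\ref{thm:main} and~\ref{thm:eval} determine the time and the number of
evaluations needed to minimize maximum cost on one machine, each up to a factor
$n^{o(1)}$. This factor is large, and we do not claim that the algorithm
competes with Lawler's rule on instances of practical size. It arises from the
polylogarithmic loss at each depth of the recursion. We do not know whether
$(n+m)\log^{O(1)}n$ time is attainable, or whether $O(n\log n)$ evaluations
suffice.

Our two upper bounds use different versions of the graph $G$. It would be
interesting to obtain both from one algorithm, ideally one that runs in
$O(m)+n^{1+o(1)}$ time. Such an algorithm would also match the classical bound
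on the densest graphs.

\end{document}
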